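\documentclass[twoside,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boW}{\mathcal{W}}
\newcommand{\hmu}{\widehat{\mu}}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmq}{Remark}

\title{The central limit theorem implies a Young tower with square integrable return time
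\footnote{\emph{keywords}: central limit theorem, stable laws, SRB measure, Young tower,
countable Markov shift, Lyapunov exponent.
\emph{2020 Mathematics Subject Classification:} 37A50, 37C40, 37D25, 60F05.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be an ergodic hyperbolic SRB measure of a $C^{1+}$ diffeomorphism $T$, in any
dimension. We find one observable, the logarithm of the unstable jacobian plus a smooth
function, which satisfies the central limit theorem if and only if $\mu$ has a Young tower with
square integrable return time. When it does, so do all H\"older observables, and their
correlations are summable if $\mu$ is mixing. When it converges to a non-Gaussian stable law,
the normalization gives the tail of the best possible tower. For $C^\infty$ surface
diffeomorphisms the smooth function can be taken to be zero, so that everything is decided by
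the fluctuations of $\log\norm{DT^n}$. The proof combines an operator renewal theorem, symbolic
dynamics and the Hahn--Banach theorem.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

Limit theorems for nonuniformly hyperbolic systems are usually proved by inducing. One builds a
Young tower \cite{You98,You99}, that is, a uniformly hyperbolic return map, and one estimates
the return time $\tau$. If $\tau\in L^2$, H\"older observables satisfy the central limit theorem
(CLT) \cite{You99,MT04}. If the tail of $\tau$ is regularly varying of index $-p$ with $1<p<2$,
stable laws typically appear instead. Gou\"ezel \cite{Gou04a} proved this for intermittent maps;
see \cite{MPT26} for recent developments.

This paper asks whether that mechanism is the only one. If we merely know that the CLT holds,
must there be a tower with $\tau\in L^2$? If we observe a stable law, must it come from a tower
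with the corresponding tail? We answer both questions positively for all ergodic hyperbolic SRB
measures, and we show that it is enough to test a single observable.

The intermittent maps of \cite{Gou04a} suggest which one. They have a fixed point of the form
$x+cx^{1+\alpha}$, and for $\alpha\geq 1/2$ a centered observable obeys the usual CLT only if it
vanishes at that point. The function $\log T'$ is zero there and has a positive average. After
centering it therefore detects every long excursion, and it satisfies the CLT exactly when
$\alpha<1/2$, which is when $\tau\in L^2$. A general system has no distinguished fixed point, and
nothing is known in advance about its long excursions. We will see that an observable of this
kind exists nevertheless.

Several converses to Young's theorems are known. Alves, Freitas, Luzzatto and Vaienti
\cite{AFLV11} obtain towers for nonuniformly expanding maps from rates of mixing or of large
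deviations, with a loss in the exponent in the polynomial case; see \cite{AM24} for systems with
contracting directions. Buzzi, Crovisier and Sarig \cite{BCS25} characterize exponential tails
for measures of maximal entropy. Climenhaga, Luzzatto and Pesin \cite{CLP22} show that every SRB
measure on a surface lifts to a tower, with no tail bound in general. Necessary conditions for
convergence in distribution are known for Gibbs--Markov maps \cite{Gou10} and for Markov chains
\cite{Che99}, where the Markov structure is given and the conclusion concerns the observable. To
our knowledge, no previous result produces a tower with controlled return time from convergence
in distribution alone.

\subsection{The results for SRB measures}

\subsubsection{Definitions}

Throughout, $T$ is a diffeomorphism with H\"older derivative of a closed manifold $M$, and $\mu$
is an ergodic hyperbolic SRB measure. This means that no Lyapunov exponent vanishes, at least
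one is positive, and the conditional measures on unstable manifolds are absolutely continuous.
Put
\begin{equation*}
J(x)=\log\bigl|\det DT_x|_{E^u(x)}\bigr|,\qquad \bar J=\int J\dd\mu .
\end{equation*}
The entropy of $\mu$ is $\bar J>0$ \cite{LS82}. The function $J$ is bounded, but in general only
measurable. Our observables form the space
\begin{equation*}
\boH=\{\psi+sJ \ |\ \psi:M\to\R \text{ H\"older},\ s\in\R\}.
\end{equation*}
We write $S_nf=\sum_{i<n}f\circ T^i$ and $\Cor(f_1,f_2)=\int f_1f_2\dd\mu-\int f_1\dd\mu\int
f_2\dd\mu$. We say that $f$ \emph{satisfies the CLT} if $(S_nf-n\int f\dd\mu)/\sqrt n$ converges
in distribution to a centered normal law, possibly degenerate. The notation $a\asymp b$ means
that $a/b$ is bounded away from $0$ and $\infty$.

We use towers in symbolic form. Let $(\Sigma,\sigma)$ be an irreducible two-sided Markov shift
on a finite or countable alphabet, with the distance $2^{-\min\{|i|\ |\ x_i\neq y_i\}}$.
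H\"older functions on $\Sigma$ are bounded, and $[x_0\dots x_n]$ denotes a cylinder. A
\emph{Young tower for $\mu$} consists of such a shift, a symbol $a$, an ergodic invariant
probability $\hmu$ of full support and a map $\pi:\Sigma\to M$ with the following properties.
\begin{itemize}
\item[(T1)] $\pi$ is H\"older, $\pi\circ\sigma=T\circ\pi$, $\pi_*\hmu=\mu$, and $J\circ\pi$ is
almost everywhere equal to a H\"older function.
\item[(T2)] The conditional probability $\omega(x)=\hmu(x_0\,|\,x_1,x_2,\dots)$ has a positive
version such that $|\log\omega(x)-\log\omega(y)|\leq C\theta^n$ whenever $n\geq1$ and $x_i=y_i$
for $0\leq i\leq n$. Here $\theta<1$.
\end{itemize}
The \emph{basis} is $Y=[a]$, with the measure $m=\hmu(\,\cdot\,|Y)$, and the \emph{return time}
$\tau$ is the first return time to $Y$. The return map $\sigma_Y$ is a two-sided Gibbs--Markov
map with full branches, and $(\Sigma,\hmu)$ is the tower of height $\tau$ over it. This is the
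structure that proofs of limit theorems extract from Young's axioms. We do not require $\pi$ to
be injective on $Y$. An observable $f\in\boH$ is identified with its H\"older lift to $\Sigma$,
and $f_Y=\sum_{i<\tau}f\circ\sigma^i$ is the induced function on $Y$.

\subsubsection{Main results}

\begin{thm}[Central limit theorem]
\label{thm_clt}
There exists $\phi\in C^\infty(M)$ such that, for $g=J+\phi-\int(J+\phi)\dd\mu$, the following
are equivalent.
\begin{enumerate}
\item The measure $\mu$ has a Young tower with square integrable return time.
\item Every $f\in\boH$ satisfies the CLT.
\item The observable $g$ satisfies the CLT.
\item For some $K$, one has $\limsup_{n}\sup_{x\in\R}\mu(|S_ng-x|\leq K\sqrt n)>0$.
\end{enumerate}
If $\mu$ is mixing, they are also equivalent to
\begin{enumerate}
\item[5.] $\sum_n|\Cor(f_1,f_2\circ T^n)|<\infty$ for all $f_1,f_2\in\boH$.
\end{enumerate}
\end{thm}

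Condition 4 only asks that, along some subsequence, a positive part of the mass stays in a
window of size $\sqrt n$. Summability of correlations is the classical first step towards the
CLT; here it is also a consequence of the CLT. When the CLT fails, the same observable measures
the failure.

\begin{thm}[Stable laws]
\label{thm_stable}
Assume that $g$ does not satisfy the CLT, and that $S_ng/B_n$ converges in distribution to a
nondegenerate law for some $B_n\to\infty$. Then this law is stable of index $p\in(1,2]$, and
$\mu$ has a Young tower with $\int\min(\tau,B_n)^2\dd m\asymp B_n^2/n$. If $p<2$, the law is
totally skewed to the left, and the following hold.
\begin{enumerate}
\item In this tower, $m(\tau>B_n)\asymp 1/n$.
\item No tower does better: any other one satisfies $\liminf_n n\,m'(\tau'>B_n)>0$.
\item For every $f\in\boH$ of zero average, the sequence $S_nf/B_n$ is tight.
\item If $\mu$ is mixing and $B_n=n^{1/p}$, then $\Cor(f_1,f_2\circ T^n)=O(n^{1-p})$ for all
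$f_1,f_2\in\boH$.
\end{enumerate}
\end{thm}

\subsection{Application to surface diffeomorphisms}

On a surface, $\bar J$ is the positive Lyapunov exponent. For smooth maps the correction $\phi$
is not needed.

\begin{thm}
\label{thm_surface}
If $M$ is a surface and $T$ is $C^\infty$, then Theorems \ref{thm_clt} and \ref{thm_stable} hold
with $\phi=0$, and $S_ng$ may be replaced in them by $\log\norm{DT^n}-n\bar J$. In particular,
\begin{equation*}
\frac{\log\norm{DT^n_x}-n\bar J}{\sqrt n}
\end{equation*}
converges in distribution to a normal law if and only if $\mu$ has a Young tower with square
integrable return time. In that case every H\"older observable satisfies the CLT.
\end{thm}

This covers, for instance, every ergodic component of positive measure and nonzero exponents of
a $C^\infty$ area preserving map. We add three comments, valid in any dimension.
\begin{enumerate}
\item By Theorem \ref{thm_tower} below, the observables satisfying the CLT form a linear subspace
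of $\boH$. Either this subspace is everything and there is a tower with $\tau\in L^2$, or it is
proper, as for intermittent maps with $\alpha\geq1/2$.
\item If $J$ agrees almost everywhere with a H\"older function, then $\boH$ is just the space of
H\"older functions. We do not know whether $J$ can be omitted from $\boH$ in general, nor whether
$\phi=0$ is always possible.
\item Theorems \ref{thm_clt} and \ref{thm_stable} use the SRB property only to obtain (T2). Their
proofs apply to any ergodic hyperbolic equilibrium measure of a H\"older potential which has
exponents of both signs.
\end{enumerate}

\subsection{Strategy of the proof}

The heart of the proof is the construction of a tower and of an observable $g$ such that
\begin{equation}
\label{key}
c\,\tau\leq -g_Y+W\qquad\text{for some $c>0$ and some nonnegative $W\in L^2(m)$.}
\end{equation}
Thus $g$ loses a definite amount per unit of time along long excursions. We start from the
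symbolic coding of Sarig and Ben Ovadia. Long excursions define measures that escape to infinity
in the coding. Such measures cannot reproduce both the statistics of $\mu$ and its unstable
jacobian, because they would then charge a fixed Pesin block. Their limits form a compact convex
set, and $g$ is a linear functional separating $\mu$ from this set.

It remains to show that $g_Y\notin L^2$ makes the sums $S_ng$ spread out faster than $\sqrt n$.
Nothing is known about the tail of $\tau$, so the perturbative theorem of \cite{Gou04a}, which
assumes an expansion of the leading eigenvalue, does not apply. We prove a version without this
assumption in Section \ref{sec_abstract} and apply it to towers in Section \ref{sec_tower}.
Section \ref{sec_construction} establishes \eqref{key}, and Section \ref{sec_proofs} concludes.
The results imported from smooth ergodic theory are stated in Theorems \ref{coding} and
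\ref{bcs}.

\section{An abstract renewal theorem}
\label{sec_abstract}

\subsection{The result}

Let $\boL$ be a complex Banach space. For $n\geq1$, let $R_n(t)$ be operators on $\boL$ depending
continuously on $t\in[-1,1]$, with $\sum_n n\sup_t\norm{R_n(t)}<\infty$. For $|z|\leq1$ put
$R(z,t)=\sum z^nR_n(t)$. We assume:
\begin{itemize}
\item[(R1)] the spectral radius of $R(z,t)$ is at most $|z|$;
\item[(R2)] $I-R(z,0)$ is invertible for $|z|=1$, $z\neq1$;
\item[(R3)] $1$ is a simple isolated eigenvalue of $R(1,0)$, and its spectral projection $P$
satisfies $P\,\partial_zR(1,0)P=\kappa P$ with $\kappa>0$.
\end{itemize}
For $|z|<1$, write $(I-R(z,t))^{-1}=\sum_{n\geq0}U_{n,t}z^n$. For $(z,t)$ near $(1,0)$, let
$\lambda(z,t)$ be the eigenvalue of $R(z,t)$ near $1$. This is the framework of
\cite{Sar02,Gou04a}.

\begin{thm}
\label{thm_abstract}
There is a continuous function $\psi$, defined near $0$, with $\psi(0)=0$, $\Ree\psi\geq0$ and
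\begin{equation}
\label{psi}
\kappa\Ree\psi(t)=1-\lambda(e^{i\Imm\psi(t)},t),\qquad 1-\lambda(1,t)=(\kappa+o(1))\psi(t),
\end{equation}
such that $\norm{U_{n,t}-\kappa^{-1}e^{-n\psi(t)}P}\to0$ when $t\to0$ and $n\to\infty$, with no
relation between $t$ and $n$.
\end{thm}

\begin{proof}
We differentiate the generating function, a classical device of renewal theory which is used for
operators in \cite{MT12}. Put $z=e^{-w}$ and $\ell(w,t)=\lambda(e^{-w},t)$ for $\Ree w\geq0$. The
derivative $\partial_w\ell$ is continuous in $(w,t)$ and equals $-\kappa$ at $(0,0)$.

\emph{Step 1: the function $\psi$.} Near $0$, the function $s\mapsto\Imm\ell(is,t)$ has
derivative close to $-\kappa$. For small $t$ it therefore has a unique small zero $s_t$, which is
continuous in $t$, with $s_0=0$. The real number $\ell(is_t,t)$ is at most $1$ by (R1). Set
\begin{equation*}
\psi(t)=\kappa^{-1}(1-\ell(is_t,t))-is_t .
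\end{equation*}
The first identity in \eqref{psi} follows. When $(w,t)\to(0,0)$, the mean value inequality gives
$1-\ell(w,t)=\kappa(w+\psi(t))+o(|w-is_t|)$. Since $\Ree w\geq0$ and $\Ree\psi\geq0$, we have
$|w-is_t|\leq|w+\psi(t)|$. Hence
\begin{equation}
\label{ell}
1-\ell(w,t)=(\kappa+o(1))(w+\psi(t)).
\end{equation}
Taking $w=0$ gives the second identity in \eqref{psi}.

\emph{Step 2: the generating function.} For $\Ree w>0$, put
\begin{equation*}
G(w,t)=\sum_n nU_{n,t}e^{-nw}=(I-R)^{-1}\,z\partial_zR\,(I-R)^{-1}.
\end{equation*}
Near $(1,0)$, the operator $(I-R)^{-1}$ is the sum of $(1-\lambda)^{-1}$ times the spectral
projection and of a bounded term. By \eqref{ell}, $(w+\psi(t))(I-R)^{-1}$ tends to
$\kappa^{-1}P$ as $(w,t)\to(0,0)$. By (R3), $(w+\psi(t))^2G(w,t)$ also tends to $\kappa^{-1}P$.

\emph{Step 3: inversion.} Fix $\epsilon>0$, and choose $\delta>0$ such that
$\norm{(w+\psi(t))^2G(w,t)-\kappa^{-1}P}\leq\epsilon$ when $\Ree w$, $|\Imm w|$ and $|t|$ are at
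most $\delta$. If $t$ is small enough, then $|\psi(t)|\leq\delta/2$, and by (R1), (R2) and
compactness $G$ is uniformly bounded on $\{0<\Ree w\leq\delta,\ \delta\leq|\Imm w|\leq\pi\}$. For
$n\geq1/\delta$ and $w=1/n+is$, we have
\begin{equation*}
nU_{n,t}=\frac1{2\pi}\int_{-\pi}^{\pi}e^{nw}G(w,t)\dd s,\qquad
ne^{-n\psi(t)}=\frac1{2\pi}\int_{\R}\frac{e^{nw}}{(w+\psi(t))^2}\dd s .
\end{equation*}
In both integrals, the range $|s|\geq\delta$ contributes at most a constant $C_\epsilon$. Since
$|e^{nw}|=e$ and $\int_\R|w+\psi(t)|^{-2}\dd s\leq\pi n$, we obtain
$\norm{U_{n,t}-\kappa^{-1}e^{-n\psi(t)}P}\leq e\epsilon/2+C'_\epsilon/n$.
\end{proof}

\subsection{The speed of convergence at $t=0$}

The next lemma is a standard application of Wiener's Lemma in Banach algebras
(\cite{BP42}, \cite[Theorem 2.2]{Gou04a}): if a Fourier series with summable operator
coefficients is pointwise invertible, then its inverse has summable coefficients.

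\begin{lem}
\label{lem_wiener}
If $\sum n^2\norm{R_n(0)}<\infty$, then $\sum\norm{U_{n,0}-\kappa^{-1}P}<\infty$.
\end{lem}

\begin{proof}
Drop $t=0$ from the notation, and put $Q=I-P$ and
\begin{equation*}
B(z)=(I-R(z))\Bigl(Q+\frac P{1-z}\Bigr)=(I-R(z))Q+\sum_{n\geq0}z^n\sum_{k>n}R_kP .
\end{equation*}
Both $B$ and $B'$ have summable coefficients, and $B(z)$ is invertible for $|z|\leq1$, $z\neq1$.
The operator $B(1)=(I-R(1))Q+R'(1)P$ is block triangular with invertible diagonal blocks, and
$PB(1)=\kappa P$. By Wiener's Lemma, $B^{-1}=\sum C_nz^n$ has summable coefficients. The same is
then true of $(B^{-1})'=-B^{-1}B'B^{-1}$, so $\sum n\norm{C_n}<\infty$. Finally,
$U_n=QC_n+P\sum_{k\leq n}C_k$ and $P\sum_kC_k=PB(1)^{-1}=\kappa^{-1}P$.
\end{proof}

\section{Results in a Young tower}
\label{sec_tower}

In this section we fix an arbitrary Young tower for $\mu$ and a H\"older function
$f:\Sigma\to\R$ of zero average. We write $X=f_Y$, and $E$ for the integral with respect to $m$.
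Then $|X|\leq C\tau$, and Kac's formula gives $E\tau=1/\hmu(Y)$ and $EX=0$. Let $d$ be the
greatest common divisor of the values of $\tau$, and put $\rho=\tau/d$ and $\kappa=E\rho$.

\subsection{First return transfer operators}

Sinai's lemma, which is valid on countable alphabets \cite{Dao13}, gives
$f=f^++u-u\circ\sigma$, where $u$ and $f^+$ are H\"older and $f^+$ only depends on the
coordinates $i\geq0$. Hence $S_nf-S_nf^+$ is uniformly bounded. Writing $X^+=(f^+)_Y$, the
function $X-X^+$ is bounded and has zero average.

For an admissible word $vb$ ending with the symbol $b$, and a one-sided sequence $y\in[b]$, put
$\omega_v(y)=\prod_{i<|v|}\omega(\sigma^i(vy))$. By (T2), $\log\omega_v$ is H\"older on $[b]$,
uniformly in $v$ and $b$. For a set $A\subset[b]$ of one-sided sequences,
\begin{equation}
\label{distortion}
\hmu(vA)=\int_A\omega_v\dd\hmu,\qquad\text{and}\qquad\omega_v\asymp\hmu[vb]/\hmu[b]
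\end{equation}
with uniform constants.

A \emph{loop} is a word $w$ in which $a$ occurs in the first position only, and such that $wa$ is
admissible. Up to a null set, the one-sided version of $Y$ is the space of sequences of loops.
Let $\boL$ be the space of bounded functions on it such that $|v(y)-v(y')|\leq C\theta^k$ when
$y$ and $y'$ share their first $k$ loops, with its usual norm. If $\theta<1$ is close enough to
$1$, the functions $\log\omega_w$ and $y\mapsto X^+(wy)$ have H\"older constants bounded
independently of the loop $w$. The transfer operator of $\sigma_Y$ is
$Lv(y)=\sum_w\omega_w(y)v(wy)$. Define
\begin{equation*}
R_n(t)v=L\bigl(1_{\{\rho=n\}}e^{itX^+}v\bigr).
\end{equation*}
Decomposing an orbit according to its returns to $Y$ gives the renewal equation
\begin{equation}
\label{renewal}
\int (U_{n,t}v)\,v'\dd m=\int_{Y\cap\sigma^{-dn}Y}e^{itS_{dn}f^+}\,v\cdot v'\circ\sigma^{dn}\dd m .
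\end{equation}

\begin{lem}
\label{lem_operators}
These operators satisfy the assumptions of Section \ref{sec_abstract}, with $Pv=Ev$ and
$\kappa=E\rho$. Moreover, $\norm{R_n(t)}\leq Cm(\rho=n)$ and
\begin{equation}
\label{eigen}
\lambda(e^{is},t)=Ee^{i(s\rho+tX^+)}+O(s^2+t^2).
\end{equation}
\end{lem}

\begin{proof}
Summing over the loops of length $dn$ and using \eqref{distortion}, we get the bound on
$\norm{R_n(t)}$, as well as $\norm{R_n(t)-R_n(t')}\leq C|t-t'|\,n\,m(\rho=n)$. Since $E\rho$ is
finite, the summability assumption holds, and $\norm{R(e^{is},t)-R(1,0)}=O(|s|+|t|)$. Summing over
words made of $k$ loops gives the usual Doeblin--Fortet inequality (see \cite[\S3.1]{Gou04a})
\begin{equation*}
\norm{R(z,t)^kv}\leq C|z|^k\bigl(\theta^k\norm v+E|v|\bigr).
\end{equation*}
This proves (R1), and shows that the essential spectral radius is at most $\theta$.

Let $|z|=1$, and suppose that $L(z^\rho v)=v$ for some nonzero $v\in\boL$. Expanding the square,
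we find $E|z^\rho v-v\circ\sigma_Y|^2=0$. By continuity, $z^\rho v=v\circ\sigma_Y$ everywhere, so
$|v|$ is constant. At the fixed point $www\dots$ of $\sigma_Y$ we get $z^{|w|/d}=1$. As this
holds for every loop, $z=1$, and then $v$ is constant. Since the powers of $L$ are bounded, the
eigenvalue $1$ is algebraically simple. This proves (R2) and (R3).

Let $\xi$ be the eigenfunction of $R(e^{is},t)$ for the eigenvalue $\lambda$, with $E\xi=1$. Then
$\norm{\xi-1}_\infty=O(|s|+|t|)$. Integrating the eigenvalue equation gives
\begin{equation*}
\lambda(e^{is},t)=Ee^{i(s\rho+tX^+)}+E\bigl[(e^{i(s\rho+tX^+)}-1)(\xi-1)\bigr].
\end{equation*}
The last term is $O(s^2+t^2)$ because $\rho$ and $X^+$ are integrable.
\end{proof}

\subsection{Characteristic functions}

\begin{prop}
\label{prop_char}
There is a continuous function $\Psi$, defined near $0$, with $\Psi(0)=0$ and $\Ree\Psi\geq0$,
such that
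\begin{gather}
\label{char}
\int e^{itS_nf}\dd\hmu-e^{-n\Psi(t)}\to0\qquad\text{when $t\to0$ and $n\to\infty$,}\\
\label{Psi}
\Psi(t)=(\hmu(Y)+o(1))\bigl(1-Ee^{itX}+O(t^2)\bigr).
\end{gather}
If $X\notin L^2$, then $\Ree\Psi(t)/t^2\to\infty$ as $t\to0$. If $X\in L^2$, then either
$\Psi(t)\sim Vt^2/2$ for some $V>0$, or $\Psi$ vanishes near $0$.
\end{prop}

\begin{proof}
Let $\psi$ be given by Theorem \ref{thm_abstract}, and put $\Psi=\psi/d$. Note that
$d\kappa=1/\hmu(Y)$. Since $X-X^+$ is bounded and centered,
\begin{equation*}
Ee^{itX}-Ee^{itX^+}=itE\bigl[(e^{itX^+}-1)(X-X^+)\bigr]+O(t^2)=O(t^2).
\end{equation*}
So \eqref{Psi} follows from \eqref{psi} and \eqref{eigen}. In particular $\psi(t)=o(t)$, because
$EX=0$. With $s=\Imm\psi(t)=o(t)$, the same two equations give
\begin{equation*}
\kappa\Ree\psi(t)=E\bigl(1-\cos(s\rho+tX^+)\bigr)+O(t^2).
\end{equation*}
If $X\notin L^2$, Fatou's lemma shows that $\Ree\psi(t)/t^2\to\infty$. If $X\in L^2$, then
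$\lambda(1,t)=1-V_Yt^2/2+o(t^2)$ with $V_Y\geq0$, and $V_Y=0$ only if $X^+$ is the coboundary of a
function in $\boL$ \cite[Theorem 3.7]{Gou04a}. In the latter case $R(1,t)$ is conjugate to $L$,
so $\lambda(1,t)=1$. We conclude by \eqref{psi}.

We prove \eqref{char} by an averaging argument, in the spirit of \cite{Zwe07}. Let
\begin{equation*}
I_n(t)=\int_{Y\cap\sigma^{-n}Y}e^{itS_nf}\dd\hmu .
\end{equation*}
This vanishes unless $d$ divides $n$. In that case, \eqref{renewal} and Theorem
\ref{thm_abstract} give $I_n(t)=d\,\hmu(Y)^2e^{-n\Psi(t)}+o(1)$. Let $K$ be a multiple of $d$,
and put $A_K=K^{-1}\sum_{i<K}1_Y\circ\sigma^i$. For $0\leq i,j<K$ we have
$S_nf=(S_{n+j-i}f)\circ\sigma^i+O(K)$, so
\begin{equation*}
\int e^{itS_nf}A_K\cdot A_K\circ\sigma^n\dd\hmu=\frac1{K^2}\sum_{i,j<K}I_{n+j-i}(t)+O(K|t|).
\end{equation*}
Exactly $K^2/d$ pairs $(i,j)$ satisfy $d\mid n+j-i$. For fixed $K$, the right side is therefore
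$\hmu(Y)^2e^{-n\Psi(t)}+o(1)$. The left side differs from $\hmu(Y)^2\int e^{itS_nf}\dd\hmu$ by at
most $2\norm{A_K-\hmu(Y)}_{L^1}$, which tends to $0$ as $K\to\infty$ by ergodicity.
\end{proof}

\subsection{Limit theorems}

Sufficient conditions of the following type are well known \cite{Gou04a,MT04,Zwe07}. We need
their necessity, which was proved for Gibbs--Markov maps in \cite{Gou10}.

\begin{thm}
\label{thm_tower}
Let $B_n\to\infty$.
\begin{enumerate}
\item If $X\in L^2$, then $f$ satisfies the CLT, and any nondegenerate limit of $S_nf/B_n$ is
normal.
\item If $X\notin L^2$, then $\sup_x\hmu(|S_nf-x|\leq K\sqrt n)\to0$ for every $K$. Moreover,
$S_nf/B_n$ converges in distribution to a given law if and only if
$(X_1+\dots+X_{\lfloor n\hmu(Y)\rfloor})/B_n$ does, where the $X_i$ are independent copies of $X$.
\end{enumerate}
\end{thm}

\begin{proof}
The first point follows at once from Proposition \ref{prop_char}. Assume $X\notin L^2$. The same
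proposition shows that the characteristic function of $Z_n=S_nf/\sqrt n$ tends to $0$ at every
$t\neq0$. Esseen's inequality
\begin{equation*}
\sup_x\hmu(|Z_n-x|\leq K)\leq CK\int_{|t|\leq1/K}\Bigl|\int e^{itZ_n}\dd\hmu\Bigr|\dd t
\end{equation*}
and dominated convergence give the first claim.

Since $t^2=o(\Psi(t))$, Equation \eqref{Psi} gives $\Psi(t)\sim\Phi(t):=-\hmu(Y)\log Ee^{itX}$.
Locally uniformly in $t$, the characteristic functions of our two sequences are
$e^{-n\Psi(t/B_n)}+o(1)$ and $e^{-n\Phi(t/B_n)}+o(1)$. Suppose that one of them converges to a
characteristic function $\zeta$. Let $I$ be the largest open interval around $0$ on which
$\zeta\neq0$. On $I$, the corresponding exponent converges to the continuous logarithm of
$\zeta$, and hence so does the other one. Thus both characteristic functions tend to $\zeta$ on
$I$. In particular, the normalized independent sums are tight. Any limit point of them is
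infinitely divisible, so its characteristic function has no zero, and it equals $\zeta$ on $I$.
This forces $I=\R$.
\end{proof}

\subsection{Correlations}

The next statement is of a familiar kind \cite{You99,Sar02,Gou04b}. We include a proof because
we need it for two-sided towers and under a bare second moment assumption.

\begin{prop}
\label{prop_cor}
Assume that $\mu$ is mixing, and let $f_1,f_2\in\boH$. If $\tau\in L^2$, then
$\Cor(f_1,f_2\circ T^n)$ is summable. If $m(\tau>n)=O(n^{-p})$ with $1<p<2$, then it is
$O(n^{1-p})$.
\end{prop}

\begin{proof}
Put $a_i=m(\rho>i)$, $e_j=\norm{U_{j,0}-\kappa^{-1}P}$ and
\begin{equation*}
\alpha_n=\sum_{i+j+k=n}a_ie_ja_k+\sum_{i>n/2}a_i .
\end{equation*}
In the first case, $e_j$ is summable by Lemma \ref{lem_wiener}, and so is $\alpha_n$. In the
second case, $e_j=O(j^{1-p})$ by \cite[Theorem 1.1]{Gou04b}, and so $\alpha_n=O(n^{1-p})$.

Let $\mu_0$ be the normalized restriction of $\hmu$ to the set of points that visit $Y$ at times
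in $d\Z$. It is invariant under $\sigma^d$, and $\mu_0|_Y=m/\kappa$. Its projection is
$T^d$-invariant and absolutely continuous with respect to $\mu$. It thus equals $\mu$, by mixing.

Let $G$ be a function of finitely many coordinates $i\leq0$, let $H$ be a function of the
coordinates $i\geq0$, and assume $|G|,|H|\leq1$. We claim that
\begin{equation}
\label{alpha}
\Bigl|\int G\cdot H\circ\sigma^{dn}\dd\mu_0-\int G\dd\mu_0\int H\dd\mu_0\Bigr|\leq C\alpha_n .
\end{equation}
Let $A_i$ be the set of points whose first visit to $Y$ at a nonnegative time occurs at time
$di$. Then $\mu_0(A_i)=a_i/\kappa$. By \eqref{distortion}, there is $u_i\in\boL$ with
$\norm{u_i}\leq Ca_i$ such that $\int_{A_i}G\cdot v\circ\sigma^{di}\dd\mu_0=E(u_iv)$ for all
bounded one-sided $v$. Put $v_k=1_{\{\rho>k\}}H\circ\sigma^{dk}$ on $Y$, so that $E|v_k|\leq a_k$.
Decomposing according to the first and last visits to $Y$ in $[0,dn]$, we get
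\begin{equation*}
\int G\cdot H\circ\sigma^{dn}\dd\mu_0=\sum_{i+j+k=n}E\bigl((U_{j,0}u_i)\,v_k\bigr)
+O\Bigl(\sum_{i>n}a_i\Bigr).
\end{equation*}
Replacing $U_{j,0}$ by $\kappa^{-1}P$ costs $O(\alpha_n)$ and leaves
$\sum_{i+k\leq n}Eu_i\cdot\kappa^{-1}Ev_k$. Since $\sum_iEu_i=\int G\dd\mu_0$ and
$\kappa^{-1}\sum_kEv_k=\int H\dd\mu_0$, this proves \eqref{alpha}.

Finally, let $0\leq r<d$ and $q=\lfloor n/3\rfloor$. Up to an error $O(\theta^q)$, the functions
$f_1$ and $f_2\circ\sigma^r$ only depend on the coordinates in $[-dq,dq]$. By \eqref{alpha},
$|\Cor(f_1,f_2\circ T^{dn+r})|\leq C(\alpha_{n-2q}+\theta^q)$.
\end{proof}

\section{Construction of the tower and of the observable}
\label{sec_construction}

\subsection{Symbolic dynamics}

Fix $\chi>0$ smaller than the absolute values of all the exponents of $\mu$. Given
$\epsilon,K>0$, the \emph{Pesin block} $\Lambda_{\epsilon,K}$ is the set of $y\in M$ along whose
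orbit there is an invariant splitting $E^s\oplus E^u$ such that, for all $n\in\Z$ and $r\geq0$,
\begin{equation*}
\max\bigl(\norm{DT^r|_{E^s(T^ny)}},\norm{DT^{-r}|_{E^u(T^ny)}}\bigr)\leq Ke^{-\chi r+\epsilon|n|}.
\end{equation*}
For a set $F$ of symbols, we write $[F]=\{x\ |\ x_0\in F\}$. Measures are always probabilities.

\begin{thm}[Sarig; Ben Ovadia; Buzzi, Crovisier and Sarig]
\label{coding}
There exist an irreducible Markov shift $\Sigma$, a H\"older map $\pi:\Sigma\to M$ with
$\pi\circ\sigma=T\circ\pi$, and $\epsilon>0$, with the following properties.
\begin{itemize}
\item[(C1)] We have $\mu=\pi_*\hmu$ for some ergodic $\hmu$. Every invariant measure on $\Sigma$
has the same entropy as its projection.
\item[(C2)] There is an invariant splitting $T_{\pi(x)}M=E^s(x)\oplus E^u(x)$ which is H\"older in
$x\in\Sigma$. Almost everywhere for every invariant measure, the exponents are negative on $E^s$
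and positive on $E^u$.
\item[(C3)] For every $K$ there is a finite set $F$ such that
$\nu(\pi^{-1}\Lambda_{\epsilon,K}\setminus[F])=0$ for every invariant measure $\nu$ on $\Sigma$.
\end{itemize}
\end{thm}

The coding was built in \cite{Sar13,BO18} and made irreducible in \cite{BCS22a}; see
\cite[\S9]{BCS25} for the version used here. It preserves entropy because it is finite-to-one on
a set which has full measure for all invariant measures. Property (C3) is the first half of the
bornological property \cite[Proposition 10.4]{BCS25}, for the coding of the homoclinic class of
$\mu$ with a parameter slightly smaller than $\chi$.

From now on we fix this coding and a symbol $a$. By irreducibility, $k=\dim E^u(x)$ is constant.
The function $\log|\det DT|_{E^u(x)}|$ is H\"older on $\Sigma$, and we still denote it by $J$. We
will often use that, if $f$ is H\"older and $x_i=y_i$ for $0\leq i\leq n$, then
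$|S_nf(x)-S_nf(y)|\leq C$ with $C$ independent of $n$.

\begin{lem}
\label{lem_gibbs}
The data $(\Sigma,a,\hmu,\pi)$ form a Young tower for $\mu$. Moreover,
$\hmu[x_0\dots x_n]\leq C(x_0,x_n)\,e^{-S_nJ(x)}$ for all $x\in\Sigma$.
\end{lem}

\begin{proof}
The argument is that of \cite{Sar11}. By (C1), (C2) and Ruelle's inequality,
$h(\nu)\leq\int J\dd\nu$ for every invariant $\nu$, with equality for $\hmu$. So $\hmu$ is an
equilibrium measure of $-J$, with pressure $0$. Let $J^+$ be the one-sided function given by
Sinai's lemma. By \cite{BS03}, we have $\omega=e^{-J^+}\xi/\xi\circ\sigma$ for a positive
one-sided function $\xi$ whose logarithm is H\"older on each cylinder $[b]$, uniformly in $b$.
This gives (T2) and, with irreducibility, full support. The bound on cylinders follows from
\eqref{distortion}.
\end{proof}

\subsection{Measures escaping to infinity}

A sequence of invariant measures $\nu_j$ on $\Sigma$ \emph{escapes} if $\nu_j[F]\to0$ for every
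finite $F$. The next proof adapts the argument by which continuity of exponents is shown to
imply strong positive recurrence in \cite{BCS25}.

\begin{lem}
\label{lem_escape}
If $\pi_*\nu_j\to\mu$ weakly and $\liminf\int J\dd\nu_j\geq\bar J$, then $(\nu_j)$ does not
escape.
\end{lem}

\begin{proof}
\emph{Step 1: convergence of the splittings.} Let $\nu^u_j$ be the image of $\nu_j$ under
$x\mapsto(\pi x,E^u(x))$, in the compact bundle of $k$-planes of $TM$. Any limit point $\nu^u$ is
invariant under $DT$, projects to $\mu$, and satisfies
\begin{equation*}
\int\log\bigl|\det DT_y|_E\bigr|\dd\nu^u(y,E)\geq\bar J .
\end{equation*}
If $y$ is Oseledets regular for $\mu$, the limit of $n^{-1}\log|\det DT_y^n|_E|$ equals $\bar J$
when $E$ is transverse to $E^s(y)$, and is smaller otherwise. By Birkhoff's theorem, the above
inequality is an equality, and $E$ is $\nu^u$-almost surely transverse to $E^s(y)$. The distance
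between $DT^nE$ and $E^u(T^ny)$ then tends to $0$. By invariance, $E=E^u(y)$ almost surely. Thus
$\nu_j^u$ converges to the lift of $\mu$ by $E^u$, and $\int J\dd\nu_j\to\bar J$.

The integral of the sum of all the exponents is $\int\log|\det DT|\dd\pi_*\nu_j$, which converges
to the corresponding quantity for $\mu$. Hence the integral of the sum of the negative exponents
converges too. The same argument for $T^{-1}$ shows that the lifts of $\nu_j$ by $E^s$ converge
to the lift of $\mu$ by $E^s$.

\emph{Step 2: a common Pesin block.} Choose $\chi'>\chi$, still smaller than the absolute values
of the exponents of $\mu$. Let $A\geq0$ bound $\log\norm{DT^{\pm1}}$, and choose $0<\eta<1/4$ with
$2\eta(A+\chi')\leq\min(\epsilon,\chi'-\chi)$. Given $N$, call a point \emph{good} if
\begin{equation*}
\norm{DT^N|_{E^s}}<e^{-\chi'N}\quad\text{and}\quad\norm{DT^{-N}|_{E^u}}<e^{-\chi'N},
\end{equation*}
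and \emph{bad} otherwise. Fix $N$ so large that the bad set has $\mu$-measure less than
$\eta^2/2$. Each of the two conditions is open in the corresponding bundle of planes. By Step 1,
the bad set in $\Sigma$ has $\nu_j$-measure less than $\eta^2$ for large $j$.

Apply the maximal ergodic inequality to $\sigma$ and $\sigma^{-1}$. On a set of $\nu_j$-measure
at least $1-2\eta$, the number of bad points among $\sigma^ix$, $|i|\leq R$, is at most
$2\eta(R+1)$ for every $R\geq0$. Let $x$ be in this set. Cutting an orbit segment into blocks of
length $N$, and averaging over the $N$ ways of doing so, we get
\begin{align*}
\log\norm{DT^r|_{E^s(\sigma^nx)}}
&\leq3NA+\sum_{i=0}^{r-1}\frac1N\log\norm{DT^N|_{E^s(\sigma^{n+i}x)}}\\
&\leq3NA-\chi'r+2\eta(A+\chi')(|n|+r+1)\\
&\leq3NA+\epsilon-\chi r+\epsilon|n| .
\end{align*}
The same bound holds for $DT^{-r}$ on $E^u$. So $\pi x\in\Lambda_{\epsilon,K}$ with
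$K=e^{3NA+\epsilon}$, which does not depend on $j$. By (C3), there is a finite set $F$ with
$\nu_j[F]\geq1/2$ for all large $j$.
\end{proof}

\subsection{Long excursions: the general case}

For a finite set $F$ of symbols, let $\tau_F$ be the first return time to $[F]$. Let $\ell_F$ be
such that any symbol of $F$ can be joined to any symbol of $F$ by an admissible path with
between $1$ and $\ell_F$ steps. We fix an increasing sequence $F_j$ of finite sets containing $a$
and exhausting the alphabet.

We say that a centered observable $g\in\boH$ \emph{detects excursions} if there are a finite set
$F\ni a$ and constants $c,C>0$ such that, for all $n$,
\begin{equation}
\label{detect}
\hmu\{x\in[F]\ |\ \tau_F(x)=n,\ S_ng(x)>-cn\}\leq Ce^{-cn}.
\end{equation}

\begin{prop}
\label{prop_general}
There exists $\phi\in C^\infty(M)$ such that $g=J+\phi-\int(J+\phi)\dd\mu$ detects excursions.
\end{prop}

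\begin{proof}
Let $\boK$ be the set of limits of $(\pi_*\nu_j,\int J\dd\nu_j)$ along escaping sequences. It is
the intersection, over finite $F$ and $\delta>0$, of the closures of the convex sets
\begin{equation*}
\Bigl\{\Bigl(\pi_*\nu,\int J\dd\nu\Bigr)\ \Big|\ \nu\text{ invariant},\ \nu[F]\leq\delta\Bigr\}.
\end{equation*}
It is therefore compact and convex. By Lemma \ref{lem_escape}, it does not meet the closed
half-line $\{\mu\}\times[\bar J,\infty)$.

If $\boK$ is empty, take $\phi=0$. Otherwise, the Hahn--Banach theorem gives $\phi\in C^0(M)$ and
$s\in\R$ such that
\begin{equation*}
\sup_{(\nu,y)\in\boK}\Bigl(\int\phi\dd\nu+sy\Bigr)<\inf_{y\geq\bar J}\Bigl(\int\phi\dd\mu+sy\Bigr).
\end{equation*}
Necessarily $s\geq0$. As $\boK$ is bounded, the inequality persists if we increase $s$ slightly
and approximate $\phi$ uniformly. After dividing by $s$, we may thus assume that $s=1$ and that
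$\phi$ is smooth. In both cases, there is $c>0$ such that
\begin{equation}
\label{separation}
\limsup_j\int g\dd\nu_j\leq-2c\qquad\text{for every escaping sequence $(\nu_j)$.}
\end{equation}

We claim that for some $F=F_j$, the set in \eqref{detect} is empty for all large $n$. If not,
then for every $j$ there is $x\in[F_j]$ with $n=\tau_{F_j}(x)\geq j\ell_{F_j}$ and
$S_ng(x)>-cn$. Extend $x_0\dots x_n$ by at most $\ell_{F_j}$ steps so as to return to $x_0$. This
defines a periodic orbit; let $\nu_j$ be its invariant measure. The orbit visits $[F_j]$ at most
$\ell_{F_j}+1$ times per period, so $\nu_j[F_j]\leq2/j$ and $(\nu_j)$ escapes. The sum of $g$
over one period is $S_ng(x)+O(\ell_{F_j})$. Hence $\int g\dd\nu_j\geq-c-O(1/j)$, which
contradicts \eqref{separation}.
\end{proof}

\subsection{Long excursions: the case of surfaces}

We will use two results of Buzzi, Crovisier and Sarig. The first is \cite[Theorem C]{BCS22b}, in
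the $C^\infty$ form noted after its statement. The second is \cite[Corollary 1.6]{BCS22a}, which
revisits \cite{RHTU11}. We write $\lambda^+(x)$ for the top Lyapunov exponent and
$\lambda^+(\nu)$ for its integral.

\begin{thm}
\label{bcs}
Let $T$ be a $C^\infty$ diffeomorphism of a closed surface.
\begin{enumerate}
\item Let $\mu_j$ be ergodic measures converging weakly to $\nu$, such that $\lim h(\mu_j)$ and
$\lim\lambda^+(\mu_j)$ exist and are positive. Then $\nu=(1-\beta)\nu'+\beta\nu''$ with
$\beta\in(0,1]$ and $\nu',\nu''$ invariant, where $\lambda^+(x)>0$ for $\nu''$-almost every $x$,
and
\begin{equation*}
\lim\lambda^+(\mu_j)=\beta\lambda^+(\nu''),\qquad\lim h(\mu_j)\leq\beta h(\nu'').
\end{equation*}
\item A transitive invariant compact set carries at most one ergodic hyperbolic SRB measure.
\end{enumerate}
\end{thm}

\begin{prop}
\label{prop_surface}
If $M$ is a surface and $T$ is $C^\infty$, then $g=J-\bar J$ detects excursions.
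\end{prop}

\begin{proof}
Assume the contrary.

\emph{Step 1: escaping measures which are almost SRB.} Fix $j$. As \eqref{detect} fails for
$F=F_j$ and $c=1/j$, there are arbitrarily large $n$ for which the set in \eqref{detect} has
measure at least $e^{-n/j}$. Below, $O_j(1)$ denotes a quantity bounded independently of $n$.

Among the words $x_0\dots x_n$ arising from that set, we can select a finite family with the same
first symbol $b$ and the same last symbol, whose cylinders have total measure at least
$e^{-n/j-O_j(1)}$. Extend all of them by the same path leading back to $b$, and drop the final
$b$. We obtain a family $\boW$ of words of the same length $N=n+O_j(1)$, which can be
concatenated freely. Let $J_w$ be the sum of $J$ over one period of the periodic point defined by
$w\in\boW$. By the choice of the words and by Lemma \ref{lem_gibbs},
\begin{equation*}
J_w\geq(\bar J-1/j)n-O_j(1),\qquad Z:=\sum_{w\in\boW}e^{-J_w}\geq e^{-n/j-O_j(1)} .
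\end{equation*}
Concatenate independent words, chosen with the probabilities $q_w=e^{-J_w}/Z$. This defines a
measure which is ergodic for $\sigma^N$. Averaging its first $N$ shifts gives an ergodic measure
$\nu_j$ for $\sigma$, with
\begin{equation*}
h(\nu_j)=\frac1N\Bigl(\sum q_wJ_w+\log Z\Bigr),\qquad
\int J\dd\nu_j=\frac1N\Bigl(\sum q_wJ_w+O(1)\Bigr).
\end{equation*}
Each word contains $O_j(1)$ symbols of $F_j$. Taking $n$ large enough, we get
\begin{equation*}
\nu_j[F_j]\leq1/j,\qquad\int J\dd\nu_j\geq\bar J-2/j,\qquad h(\nu_j)\geq\int J\dd\nu_j-2/j .
\end{equation*}

\emph{Step 2: identification of the limit.} Let $\mu_j=\pi_*\nu_j$, so that
$h(\mu_j)=h(\nu_j)$ and $\lambda^+(\mu_j)=\int J\dd\nu_j$. Using Ruelle's inequality and passing
to a subsequence, we may assume that $\mu_j\to\nu$, and that $h(\mu_j)$ and $\lambda^+(\mu_j)$
tend to the same limit $y\geq\bar J>0$. The first part of Theorem \ref{bcs} gives
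\begin{equation*}
\beta\lambda^+(\nu'')=y\leq\beta h(\nu'').
\end{equation*}
As in \cite[\S1.5]{BCS22b}, Ruelle's inequality then shows that almost every ergodic component of
$\nu''$ satisfies $h=\lambda^+>0$. Such a component is a hyperbolic SRB measure \cite{Led84}.

Since $\hmu$ has full support, $\pi(\Sigma)\subset\supp\mu$. These components are therefore
carried by $\supp\mu$, which is transitive because $\mu$ is ergodic. By the second part of
Theorem \ref{bcs}, they all equal $\mu$. So $\nu''=\mu$ and $\beta\bar J=y\geq\bar J$, which
forces $\beta=1$ and $\nu=\mu$. As $(\nu_j)$ escapes, this contradicts Lemma \ref{lem_escape}.
\end{proof}

\subsection{The return time to the basis}

\begin{prop}
\label{prop_key}
If $g$ detects excursions, then \eqref{key} holds.
\end{prop}

\begin{proof}
Let $F$ and $c$ be as in \eqref{detect}. For $y\in Y$, let $N(y)$ be the number of visits to
$[F]$ at times in $[0,\tau(y))$. We first show that $N$ has an exponential tail. For $b\in F$,
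choose an admissible word $bv_b$ ending with $a$, with $1\leq|v_b|\leq\ell_F$. By
\eqref{distortion}, there is $\delta>0$ such that $\hmu[vbv_b]\geq\delta\hmu[vb]$ for every
admissible word $vb$ with $b\in F$. The set $\{N>r\}$ is a disjoint union of cylinders $[vb]$
which end at the $r$th return to $[F]$. On $[vbv_b]$ we have $N\leq r+\ell_F$. Hence
$m(N>r+\ell_F)\leq(1-\delta)\,m(N>r)$.

On $[F]$, put $D=\max(S_{\tau_F}g+c\tau_F,0)$. This function is at most $C\tau_F$, and it
vanishes outside the sets in \eqref{detect}. So $D\in L^4$. Let $\sigma_F$ be the first return
map to $[F]$, which preserves the restriction of $\hmu$. Cutting an excursion from $Y$ at its
visits to $[F]$, we get
\begin{equation*}
g_Y+c\tau\leq W:=\sum_{r\geq0}1_{\{N>r\}}\,D\circ\sigma_F^r .
\end{equation*}
By H\"older's inequality, $\norm W_{L^2(m)}\leq C\norm D_{L^4}\sum_rm(N>r)^{1/4}<\infty$.
\end{proof}

\section{Proof of the main theorems}
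\label{sec_proofs}

We use the tower of Lemma \ref{lem_gibbs} and the observable $g$ of Proposition
\ref{prop_general}. The only property of $g$ that we need is \eqref{key}, which holds by
Proposition \ref{prop_key}.

\subsection{Proof of Theorem \ref{thm_clt}}

If some tower has a square integrable return time, then in that tower $f_Y\in L^2$ for every
$f\in\boH$. Theorem \ref{thm_tower} gives $1\Rightarrow2$. The implications
$2\Rightarrow3\Rightarrow4$ are clear. If 4 holds, then $g_Y\in L^2$ by Theorem \ref{thm_tower},
and $\tau\in L^2$ by \eqref{key}. So $4\Rightarrow1$.

If $\mu$ is mixing, $1\Rightarrow5$ is Proposition \ref{prop_cor}. Finally, 5 implies
$\int(S_ng)^2\dd\mu=O(n)$, and 4 follows from Chebyshev's inequality. \qed

\subsection{Proof of Theorem \ref{thm_stable}}

Put $X=g_Y$. As $g$ does not satisfy the CLT, Theorem \ref{thm_tower} shows that $X\notin L^2$,
that $B_n^2/n\to\infty$, and that the sums of $\lfloor n\hmu(Y)\rfloor$ independent copies of
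$X$, divided by $B_n$, converge to the same law as $S_ng/B_n$. We now use the classical theory of
independent sums \cite[Chapter XVII]{Fel71}.

The limit is obtained without centering, so it is strictly stable, of some index $p$. Since $X$
is integrable, $p\geq1$. The convergence criterion for triangular arrays gives
$E\min(|X|,B_n)^2\asymp B_n^2/n$; the contribution of the truncated mean is negligible because
$n/B_n^2\to0$. By \eqref{key}, we have $c\tau-W\leq|X|\leq C\tau$. Hence
$E\min(\tau,B_n)^2\asymp B_n^2/n$.

Assume now $p<2$. There are $c_\pm\geq0$, not both zero, such that
\begin{equation*}
n\,m(\pm X>xB_n)\to c_\pm x^{-p}\qquad\text{for all $x>0$.}
\end{equation*}
By \eqref{key}, $X\leq W\in L^2$, so $c_+=0$ and the law is totally skewed to the left. A
strictly stable law of index $1$ has $c_+=c_-$, so $p>1$. The function $G(x)=m(-X>x)$ is
regularly varying of index $-p$, and $G(B_n)\asymp1/n$. Moreover,
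\begin{equation*}
G(Cx)\leq m(\tau>x)\leq G(cx/2)+m(W>cx/2),
\end{equation*}
where the last term is $O(x^{-2})$. Thus $m(\tau>x)\asymp G(x)$ for large $x$. This proves the
first point, and the fourth one follows from Proposition \ref{prop_cor}.

Consider any other tower, with basis $Y'$. Theorem \ref{thm_tower} applies there too, and shows
that $n\,m'(-g_{Y'}>xB_n)$ has a positive limit for every $x>0$. Since $|g_{Y'}|\leq C\tau'$, the
second point follows.

Finally, let $f\in\boH$ have zero average. As $|f_Y|\leq C\tau$ and $Ef_Y=0$, Karamata's theorem
gives
\begin{equation*}
|1-Ee^{itf_Y}|\leq C\,E\min(t^2\tau^2,|t|\tau)\leq CG(1/|t|)
\end{equation*}
for small $t$. We also have $t^2=O(G(1/|t|))$. By Proposition \ref{prop_char}, for every $t$,
\begin{equation*}
\limsup_n\Bigl|1-\int e^{itS_nf/B_n}\dd\mu\Bigr|\leq C\limsup_n nG(B_n/|t|)\leq C'|t|^p .
\end{equation*}
This implies that $S_nf/B_n$ is tight. \qed

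\subsection{Proof of Theorem \ref{thm_surface}}

By Propositions \ref{prop_surface} and \ref{prop_key}, the observable $g=J-\bar J$ satisfies
\eqref{key}. The two proofs above therefore apply to it. For almost every $x$, there is a finite
$C(x)$ such that
\begin{equation*}
\norm{DT^n|_{E^u(x)}}\leq\norm{DT^n_x}\leq C(x)\norm{DT^n|_{E^u(x)}}\qquad\text{for all $n\geq0$,}
\end{equation*}
because $E^s(x)$ is a contracted complement of $E^u(x)$. Hence
$\log\norm{DT^n_x}-n\bar J-S_ng(x)$ is almost surely bounded in $n$. Such a difference affects
neither the limit laws nor condition 4 of Theorem \ref{thm_clt}. \qed

\end{document}
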